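# The realisation problem for labelled Markov chains is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Language equivalence of labelled Markov chains is a linear-algebraic notion. The language of a chain has a minimal description by matrices, possibly with negative entries, and two such descriptions can be compared in polynomial time. The realisation problem asks for the way back: given such a description of a stochastic process, does some finite labelled Markov chain (hidden Markov model) generate it? The question dates from 1959, and the known characterisation is not effective.

We prove that the problem is undecidable. This holds for stationary, exponentially mixing binary processes of bounded rank that are arbitrarily small perturbations of a fair coin. Moreover, no algorithm separates the processes generated by a chain with rational probabilities from those at total variation distance 1 from every chain and every finite-dimensional quantum model. Hence quantum realisation is also undecidable, and the number of hidden states has no computable bound. The same construction gives undecidability of existential language equivalence under finite-memory strategies, and of the existence of polyhedral or semialgebraic invariants for linear programs without guards.

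## 1 Introduction

**Probabilistic models.** A *labelled Markov chain* (LMC) moves at random through finitely many states and shows only their labels. Its *language* is the resulting distribution on label sequences. In statistics the model is called a hidden Markov model, or a function of a finite Markov chain.

**Behavioural equivalence.** Two LMCs are *language-equivalent* if they have the same language. The probability of a word is a product of matrices, so linear algebra decides equivalence and also removes all redundant dimensions [24]. The least possible dimension is the *rank* of the language. The reduced matrices may have negative entries, in which case they no longer describe a Markov chain.

**Existential equivalence.** Fatmi, Kiefer, Main and Parker [11] study language equivalence when the graph of an LMC is known and its probabilities are not. Their existential problem asks whether some choice of probabilities makes two initial distributions equivalent. They reduce non-negative matrix factorisation to it and place it in $\exists\mathbb R$. We consider the case where the graph is unknown too.

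**Realisation.** The *realisation problem* asks whether a given process of finite rank is the language of some LMC. Gilbert [16] showed that finite rank is necessary and conjectured that it is sufficient. The conjecture is false [9, 15].

For example, let a process emit independent blocks $1^n0$ with probability proportional to $2^{-n}(1+r^n\cos n\varphi)$, where $\cos\varphi=3/5$. Its rank is at most 3. For $0<r<1$ it is the language of an LMC [25]. For $r=1$ it is not, by Perron–Frobenius theory, because $e^{i\varphi}$ is not a root of unity.

Heller [17] proved that a process is realisable exactly when a certain invariant polyhedral cone exists. This gives no algorithm, since the number of generators of the cone is not bounded. Anderson [1] and Vidyasagar [26] discuss this gap and give sufficient conditions. We show that no effective characterisation exists.

**Contributions.** First, we prove that the realisation problem is undecidable (Theorem 2). The processes in the reduction are binary, stationary, exponentially mixing and of bounded rank. Given all earlier bits, each bit has probability within $\varepsilon$ of $1/2$.

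Second, the negative instances are at total variation distance 1 from every process generated by an LMC or by a finite-dimensional quantum system. Thus approximate realisation and quantum realisation are undecidable as well, and the size of a realisation has no computable bound (Corollary 13).

Third, we show that an arbitrarily small perturbation of the matrices makes any stationary process of finite rank realisable (Proposition 12). So the gap in Theorem 2 cannot be replaced by a gap in the parameters.

Finally, we derive undecidability results for labelled Markov decision processes, program invariants and rational series (Corollaries 14–16). Table 1 places the main results in context.

| Permitted realisations | Status |
|---|---|
| LMCs on a given graph, or with a given number of states | decidable in the theory of the reals |
| all LMCs | $\Sigma_1^0$-complete (Corollary 13) |
| all finite-dimensional quantum models | $\Sigma_1^0$-complete (Corollary 13) |

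*Table 1. Realisation of a process given by a rational linear representation.*

**Related work.** It is undecidable whether given matrices define a probability distribution at all [8]. That result does not settle our problem. Our inputs are promised to be processes. Also, non-negativity has finite refutations, whereas realisability has finite certificates, so the reduction must run in the opposite direction. To our knowledge, no undecidability result for the realisation problem was known.

Series with non-negative representations are characterised over a one-letter alphabet [25] and in the commutative case of polynomial growth [19]. Identifiability asks whether a realisation is unique [4], and its complexity is studied in [27]. Quantum realisation was studied by Monras and Winter [23]. Fanizza, Lumbreras and Winter [10] found processes of finite rank with no quantum realisation. We borrow their idea of confronting a semialgebraic cone with an exponential curve.

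Monniaux [21] proved that the existence of polyhedral invariants is undecidable for programs with a non-linear guard. We borrow his idea of placing the configurations of a machine on a strictly convex curve. Monniaux and Seidl [22] need only linear guards. Fijalkow et al. [13] treat programs without guards, but for non-convex semilinear invariants. In our setting there are no guards and invariants are convex, so every wrong move must be allowed and must still lead into a polyhedral cone. Arranging this is the main step.

**Outline.** Section 2 fixes notation and Section 3 states the problems and the main theorem. Section 4 contains the central construction. Section 5 turns it into a process, and Section 6 derives the consequences. Section 7 concludes. Routine proofs are in the appendix.

## 2 Preliminaries

**Processes.** A *process* over a finite alphabet $L$ is a probability measure $P$ on $L^\omega$. We write $P(w)$ for the probability of the prefix $w$, and $P(\cdot\mid w)$ for the law of what follows this prefix. The process is *stationary* if $\sum_{a}P(aw)=P(w)$ for all $w$. The *total variation distance* is $d(P,Q)=\sup_E|P(E)-Q(E)|$. A process over $\{0,1\}$ is *$\varepsilon$-fair* if $|P(a\mid w)-\frac12|\le\varepsilon$ for every word $w$ and bit $a$.

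**Linear representations.** A *series* is a function $f\colon L^*\to\mathbb R$. A *representation* of $f$ consists of a row vector $\alpha$, square matrices $(M_a)_{a\in L}$ and a column vector $\eta$ such that $f(w)=\alpha M_w\eta$. Here $M_{a_1\cdots a_k}=M_{a_1}\cdots M_{a_k}$. The representation is *rational*, or *non-negative*, if all its entries are.

A representation is *minimal* if both the vectors $\alpha M_w$ and the vectors $M_w\eta$ span the whole space. A minimal representation can be computed from any rational one [24, 2]. We identify a process with the series $w\mapsto P(w)$.

**Markov chains.** An LMC is a tuple $(S,\tau,\ell,L)$ with a finite state set $S$, a stochastic matrix $\tau$ and a labelling $\ell\colon S\to L$. Together with an initial distribution, it *generates* the law of its label sequence. Putting labels on transitions gives the same class of processes: use the transitions as states.

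**Generators.** A set in $\mathbb R^k$ is *semialgebraic* if it is a finite Boolean combination of polynomial inequalities. A *generator* consists of a compact semialgebraic set $\Omega$ of row vectors, matrices $(N_a)_{a\in L}$ and a column vector $\zeta$ such that
$$\omega\zeta=1\ \ (\omega\in\Omega),\qquad \Omega N_a\subseteq\mathbb R_{\ge0}\,\Omega\ \ (a\in L),\qquad \sum_aN_a\zeta=\zeta .$$
Each $\omega\in\Omega$ generates the process $Q_\omega(w)=\omega N_w\zeta$. If $Q_\omega(w)>0$, then $Q_\omega(\cdot\mid w)=Q_{\omega'}$ for some $\omega'\in\Omega$.

An LMC is a generator whose set $\Omega$ is the probability simplex. A *quantum model* is a generator in which $\Omega$ is the set of density matrices of a fixed size, the $N_a$ are completely positive maps, and $\zeta$ is the trace. Every LMC can be simulated by a quantum model using diagonal density matrices.

## 3 Realisation problems

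**Definition 1.** A process is *realisable* if an LMC generates it, and *quantum realisable* if a quantum model generates it. The corresponding decision problems take as input a rational representation that is promised to define a process.

**Theorem 2.** *There is a constant $d_0$ such that the following holds for every rational $\varepsilon\in(0,\frac1{10}]$. No algorithm, given a rational representation of dimension at most $d_0$ of a stationary $\varepsilon$-fair process $P$, distinguishes between these two cases:*

1. *$P$ is generated by an LMC with rational probabilities.*
2. *$d(P,Q)=1$ for every process $Q$ generated by any generator.*

*This remains true under the promise that $P$ mixes exponentially: for all $w$ and $k$, deleting the first $2k$ bits of $P(\cdot\mid w)$ gives a process within distance $(21/25)^k$ of $P$.*

The proof works with invariants. An *invariant* of a representation $(\alpha,(M_a),\eta)$ is a set $I$ of row vectors such that
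$$\alpha\in I,\qquad IM_a\subseteq I\ \ (a\in L),\qquad z\eta\ge0\ \ (z\in I).$$
A non-negative representation has the non-negative orthant as an invariant. The following converse is classical [17, 2]; Appendix A gives the short proof.

**Lemma 3.**

1. *If a representation of $f$ has an invariant that is a finitely generated cone, then $f$ has a non-negative representation. The latter is rational if the given representation and the generators of the cone are.*
2. *If a probability distribution on $L^*$ has a non-negative rational representation, then it is the output distribution of a finite transition-labelled chain with rational probabilities that stops almost surely.*

## 4 Realisability of series

We construct a non-negative series $h$ that has a polyhedral invariant if a given computation halts, and no semialgebraic invariant otherwise.

### 4.1 The construction

We use an arithmetic form of the halting problem in the style of Conway [7]. Its proof is in Appendix B.

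**Lemma 4.** *There are integers $B\ge2$, $\kappa_r\ge1$ and $\beta_r\ge0$ for $0\le r<B$, with at most six distinct values $\kappa_r$, such that the following holds. Let*
$$g(n)=\kappa_r\lfloor n/B\rfloor+\beta_r,\qquad r=n\bmod B .$$
*Then it is $\Sigma^0_1$-hard to decide, given $n_0\in\mathbb N$, whether the orbit $\{n_0,g(n_0),g^2(n_0),\dots\}$ is bounded.*

**Intuition.** A word over $\Gamma=\{a,b_0,\dots,b_{B-1}\}$ proposes a computation of the orbit. A register $x$ holds the current value. Each $a$ subtracts $B$ from $x$ and increments a quotient register $y$. The letter $b_r$ claims that $x=r$ and then loads $\kappa_ry+\beta_r$ into $x$.

A false claim creates a penalty, which afterwards grows faster than everything else. A word can avoid penalties by never making a claim, but then $x$ tends to $-\infty$ and a coordinate holding $\rho^{-x}$ dominates instead. One fixed polyhedral cone absorbs both behaviours.

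**The representation.** Let $A=\{\kappa_0,\dots,\kappa_{B-1}\}$ and put
$$c=\max\bigl\{B+1,\ \max_r(\kappa_r+\beta_r)\bigr\},\qquad \rho=2c,\qquad K=2\rho^B .$$
Vectors have the form $z=(v,e,p)$, where $v=(t,x,y,(e_\kappa)_{\kappa\in A})$. The dimension is at most 11. The matrices $M_\sigma$ act as follows.

| letter | $t'$ | $x'$ | $y'$ | $e_\kappa'$ | $e'$ | $p'$ |
|---|---|---|---|---|---|---|
| $a$ | $t$ | $x-Bt$ | $y+t$ | $\rho^{-\kappa}e_\kappa$ | $\rho^Be$ | $Kp$ |
| $b_r$ | $t$ | $\kappa_ry+\beta_rt$ | $0$ | $t$ | $\rho^{-\beta_r}e_{\kappa_r}$ | $K\bigl(p+\rho^re+x-(r+1)t\bigr)$ |

The initial vector $\alpha$ has $t=1$, $x=n_0$, $y=0$, $e_\kappa=1$, $e=\rho^{-n_0}$ and $p=0$. The vector $\eta$ selects the coordinate $p$. Let $h(w)=\alpha M_w\eta$, and call the vectors $\alpha M_w$ *reachable*.

With $\|\cdot\|$ the maximum norm, every vector and every letter satisfy
$$\|v'\|\le c\|v\|\qquad\text{and}\qquad |x-(r+1)t|\le c\|v\|\quad(0\le r<B).\tag{1}$$
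Define $\pi(m)=\rho^{-m}-1+m$ for $m\in\mathbb Z$. Then $\pi(0)=0$. For $m\ge1$ we have $\pi(m)\ge\rho^{-m}>0$. For $m\le-1$ we have $\pi(m)>0$ because $\rho^{|m|}>1+|m|$.

**Lemma 5.** *Every reachable vector satisfies $t=1$, $x\in\mathbb Z$, $y\in\mathbb N$, $e=\rho^{-x}$, $e_\kappa=\rho^{-\kappa y}$ and $p\ge0$. On such a vector, $b_r$ replaces $p$ by $K(p+\pi(x-r))$. The reachable vectors with $p=0$ are exactly those with $(x,y)=(n-jB,\,j)$ and $p=0$, where $n$ is in the orbit and $j\in\mathbb N$.*

*Proof.* The first two statements follow from the table by induction on the word. For the third, note that a positive $p$ stays positive. Start from $(x,y,p)=(n,0,0)$ and read $a^jb_r$. The coordinate $p$ remains zero exactly when $n-jB=r$, that is, when $j=\lfloor n/B\rfloor$ and $r=n\bmod B$. In that case the new value of $(x,y)$ is $(g(n),0)$. ∎

In particular, $h\ge0$ whatever the orbit does.

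### 4.2 Bounded orbits

**Proposition 6.** *If the orbit is bounded, then $(\alpha,(M_\sigma),\eta)$ has an invariant that is a cone generated by finitely many rational vectors. Hence $h$ has a non-negative rational representation.*

*Proof.* Consider
$$\mathcal C=\{(v,e,p)\mid t,e,p\ge0,\ \ e_\kappa\ge0\ (\kappa\in A),\ \ p+e\ge2c\|v\|\}.$$
This cone is given by finitely many rational linear inequalities, so finitely many rational vectors generate it.

We first show that every letter maps $\mathcal C$ into itself. The coordinates $t$, $e$ and $e_\kappa$ clearly stay non-negative. For the letter $a$ we have $p'\ge0$ and, by (1),
$$p'+e'\ge\rho(p+e)\ge4c^2\|v\|\ge2c\|v'\| .$$
For the letter $b_r$ we use $\rho^re\ge e$ and (1) to obtain
$$p'\ge K\bigl(p+e-c\|v\|\bigr)\ge Kc\|v\|\ge2c\|v'\| .$$

We next show that only finitely many reachable vectors lie outside $\mathcal C$. By Lemma 5, reachable vectors meet all the sign conditions, so only the last inequality can fail.

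Consider those with $p=0$. The orbit is finite, so fix one of its values $n$. Along $(x,y)=(n-jB,j)$, the coordinate $e=\rho^{jB-n}$ grows exponentially in $j$, while $\|v\|$ grows linearly. Thus only finitely many reachable vectors with $p=0$ lie outside $\mathcal C$.

Now let $z\notin\mathcal C$ be reachable with $p>0$, and fix a word leading to it. Since $\mathcal C$ is closed under the letters, all earlier vectors along this word are outside $\mathcal C$. In particular, this holds for the last vector with $p=0$. There are therefore finitely many possibilities for the first vector with $p>0$. From that point on, each letter multiplies $p$ by at least $K\ge2c$, and $\|v\|$ by at most $c$. So $\mathcal C$ is entered within a bounded number of further letters, which leaves finitely many possibilities for $z$.

The cone generated by $\mathcal C$ and these finitely many reachable vectors is an invariant. Lemma 3 gives the last claim. ∎

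### 4.3 Unbounded orbits

For the converse we must exclude all representations, of any dimension. We also allow a rescaling and an additive constant, as Section 5 needs both.

**Proposition 7.** *Suppose that the orbit is unbounded. Let $f(w)=c_0+\delta\theta^{|w|}h(w)$, where $c_0\in\mathbb R$, $\delta>0$ and $\theta K>1$. Then no representation of $f$ has a semialgebraic invariant.*

*Proof.* Suppose that a representation $(\gamma,(N_\sigma),\zeta)$ of $f$ has a semialgebraic invariant $I$. Put $z_u=\gamma N_u$ for $u\in\Gamma^*$, and let $V$ be the span of these vectors. Write $p_u,e_u,x_u$ for the coordinates of $\alpha M_u$.

Let $k=jB+r$ with $0\le r<B$. By Lemma 5,
$$f(u\,a^jb_r\,a^m)=c_0+\delta K\theta^{|u|+j+1}(\theta K)^m\bigl(K^jp_u+\pi(x_u-k)\bigr).$$
Hence the limit
$$\Phi_k(z)=\lim_{m\to\infty}\frac{z\,N_{a^jb_ra^m}\,\zeta}{\delta K\theta^{j+1}(\theta K)^m}$$
exists for each $z=z_u$. By linearity it defines a linear functional on $V$. This functional is non-negative on $I\cap V$, because $I$ is an invariant. Moreover,
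$$\Phi_k(z_u)=\theta^{|u|}\bigl(K^{\lfloor k/B\rfloor}p_u+\rho^ke_u+x_u-(k+1)\bigr).\tag{2}$$

The four sequences $K^{\lfloor k/B\rfloor}$, $\rho^k$, $1$ and $k+1$ have different orders of growth, so they are linearly independent. We can therefore solve (2) at four suitable values of $k$. This yields linear functionals $\hat p,\hat e,\hat x,\hat t$ on $V$ with
$$(\hat p,\hat e,\hat x,\hat t)(z_u)=\theta^{|u|}(p_u,e_u,x_u,1)\qquad\text{for all }u.$$
Since the $z_u$ span $V$, for every $k$ we have
$$\Phi_k=K^{\lfloor k/B\rfloor}\hat p+\rho^k\hat e+\hat x-(k+1)\hat t\qquad\text{on }V.\tag{3}$$

Consider the planar set
$$Y=\bigl\{\bigl(\hat x(z)/\hat t(z),\ \hat e(z)/\hat t(z)\bigr)\ \big|\ z\in I\cap V,\ \hat p(z)=0,\ \hat t(z)>0\bigr\}.$$
It is semialgebraic by the Tarski–Seidenberg theorem [5]. Let $n$ be in the orbit. By Lemma 5, $(n,\rho^{-n})\in Y$. On the other hand, (3) with $k=n$ shows that every point $(n,\xi)\in Y$ satisfies $\rho^n\xi\ge1$. Thus $(n,\rho^{-n})$ lies on the boundary of $Y$.

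The boundary of $Y$ is contained in the zero set of a non-zero polynomial: take the product of the non-zero polynomials in a quantifier-free description of $Y$. Write this polynomial as $\sum_iq_i(X_1)X_2^i$. Then $\sum_iq_i(n)\rho^{-in}=0$ for every $n$ in the orbit. For large $n$, however, the term with the least $i$ such that $q_i\ne0$ outweighs all the others. This contradicts the unboundedness of the orbit. ∎

## 5 Realisability of processes

### 5.1 A perturbation of the fair coin

Fix a rational $\varepsilon\in(0,\frac1{10}]$. Put $D=\rho^B+n_0+1$ and
$$\theta=\frac{1+\varepsilon}{K},\qquad \delta=\frac{\varepsilon}{2D},\qquad f(w)=1+\delta\theta^{|w|}h(w).$$

**Lemma 8.** *For all $w\in\Gamma^*$ and $\sigma\in\Gamma$, we have $1\le f(w)\le f(w\sigma)\le(1+\varepsilon)f(w)$.*

*Proof.* After $w$ we have $x\ge-B|w|$, since each $b_r$ loads a non-negative value. Hence $e\le\rho^{B|w|}$. Also $|x|\le(n_0+1)c^{|w|}$ by (1). So $h(w\sigma)=K(h(w)+\Delta)$ with $0\le\Delta\le D\rho^{B|w|}$. It follows that
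$$f(w\sigma)=1+(1+\varepsilon)(f(w)-1)+(1+\varepsilon)\delta\theta^{|w|}\Delta .$$
As $\theta\le\rho^{-B}$, the last term lies in $[0,\varepsilon]$. The claim follows, because $h\ge0$. ∎

Enumerate $\Gamma$ as $\sigma_1,\dots,\sigma_q$, and add an end marker $\sigma_0=\#$. Encode $\sigma_i$ by $1^i0$ for $0\le i<q$, and $\sigma_q$ by $1^q$. This is a complete prefix code. Let $\lambda_\sigma=2^{-l}$, where $l$ is the length of the codeword of $\sigma$, and extend $\lambda$ multiplicatively to words. Then $\lambda_\#=\sum_{\sigma\in\Gamma}\lambda_\sigma=\frac12$. Define
$$F(w)=\tfrac12\sum_{u\in\Gamma^*}\lambda_uf(wu),\qquad \Lambda(w)=\frac{\lambda_wf(w)}{2Z},$$
where $Z$ is the value of $F$ at the empty word. Lemma 8 gives
$$f(w)\le F(w)\le f(w)/(1-\varepsilon).\tag{4}$$
So $\Lambda$ is a probability distribution on $\Gamma^*$. Draw $w_1,w_2,\dots$ independently from $\Lambda$, and let $P^\circ$ be the law of the encoding of $w_1\#w_2\#\cdots$.

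**Proposition 9.** *The limit $P(w)=\lim_{k\to\infty}\sum_{|u|=k}P^\circ(uw)$ exists and defines a stationary process. This process is $\varepsilon$-fair, mixes as stated in Theorem 2, and satisfies $P(\cdot\mid w00)=P^\circ$ for all $w$. A rational representation of $P$ of dimension at most $12q$ is computable from $n_0$ and $\varepsilon$.*

*Proof sketch.* By Lemma 8 and (4), the conditional probability of each letter $\sigma$ is close to $\lambda_\sigma$, so the bits are almost fair. The pattern $00$ always ends a block. Two copies of the process can be coupled until both emit this pattern, which gives convergence and mixing. Appendix C.1 contains the full proof. ∎

### 5.2 Proof of Theorem 2

**Proposition 10.** *If the orbit is bounded, then $P$ is generated by an LMC with rational probabilities.*

*Proof.* By Proposition 6, $h$ has a non-negative rational representation. Hence so do $f$ and $\Lambda$. Lemma 3 gives a chain that outputs a word with law $\Lambda$ and stops. Let it emit $\#$ and restart instead of stopping, and spell out each codeword using intermediate states. This yields an LMC for $P^\circ$.

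The Cesàro averages of its state distributions converge to a rational distribution. By the definition of $P$, the LMC generates $P$ from that distribution. ∎

For the other case we use the theorem of Blackwell and Dubins [3]. It states that if a process $R$ is absolutely continuous with respect to a process $Q$, then $d(R(\cdot\mid u_k),Q(\cdot\mid u_k))\to0$ for $R$-almost every infinite word, where $u_k$ is its prefix of length $k$. A similar combination of merging and compactness appears in [6].

**Proposition 11.** *If the orbit is unbounded, then $d(P,Q_\omega)=1$ for every generator $(\Omega,(N_0,N_1),\zeta)$ and every $\omega\in\Omega$.*

*Proof.* Suppose that $d(P,Q_\omega)<1$. Normalising the common part of the two measures gives a process $R$ that is absolutely continuous with respect to both. Apply the Blackwell–Dubins theorem twice. For $R$-almost every infinite word, we obtain
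$$d\bigl(P(\cdot\mid u_k),Q_\omega(\cdot\mid u_k)\bigr)\to0 .$$
Since $P$ is $\varepsilon$-fair, $P$-almost every word contains $00$ infinitely often, and hence so does $R$-almost every word. Fix a word with both properties, and restrict attention to its prefixes $u_k$ that end in $00$.

For these prefixes, $P(\cdot\mid u_k)=P^\circ$, and $Q_\omega(\cdot\mid u_k)=Q_{\omega_k}$ for some $\omega_k\in\Omega$. By compactness, a subsequence of $(\omega_k)$ converges to some $\omega^*\in\Omega$. The probability of each finite word is continuous in the initial vector, so $Q_{\omega^*}=P^\circ$.

Write $\langle w\rangle$ for the encoding of $w\in\Gamma^*$. Then $\Lambda(w)=P^\circ(\langle w\rangle0)=\omega^*N_{\langle w\rangle}N_0\zeta$. Therefore $f$ has the representation with initial vector $2Z\omega^*$, matrices $N_{\langle\sigma\rangle}/\lambda_\sigma$ and final vector $N_0\zeta$. The semialgebraic set $\mathbb R_{\ge0}\,\Omega$ is an invariant of this representation. As $\theta K=1+\varepsilon>1$, this contradicts Proposition 7. ∎

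Theorem 2 follows from Lemma 4 and Propositions 9–11, with $d_0=12(B+1)$. ∎

### 5.3 Small perturbations of the representation

Theorem 2 has the largest possible gap in total variation distance. In the parameters of the representation there is no gap at all, as the following observation shows. The perturbation restarts the process after each letter, unobserved, with probability $\chi$.

**Proposition 12.** *Let $(\alpha,(M_a),\eta)$ be a minimal representation of a stationary process, and let $0<\chi<1$. Replacing each $M_a$ by $(1-\chi)M_a+\chi M_a\eta\alpha$ yields a stationary realisable process.*

*Proof sketch.* The perturbed matrices map the convex hull of the conditional laws into its relative interior. A polytope fits in between and gives a polyhedral invariant. See Appendix C.2. ∎

## 6 Consequences

**Complexity and size.**

**Corollary 13.** *Realisability and quantum realisability are $\Sigma^0_1$-complete, already for the processes in Theorem 2. No computable function of the input bounds the size of a smallest realisation of a realisable process, in either model.*

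*Proof.* Hardness follows from Lemma 4 and Propositions 9–11. Two representations of dimensions $k$ and $k'$ define the same series if they agree on all words of length less than $k+k'$ [2]. So the existence of an LMC or a quantum model of a given size is a sentence in the decidable theory of the reals. Enumerating sizes semi-decides both problems, and a computable bound on the size would decide them. ∎

**Existential equivalence in MDPs.** Given a labelled Markov decision process (MDP) and two initial distributions, one may ask whether some strategy makes them language-equivalent. For memoryless strategies this problem is $\exists\mathbb R$-complete [18, 11]. For unrestricted strategies, trace refinement is undecidable [12].

We settle the case of *finite-memory* strategies. These keep a finite memory and may randomise both their actions and their memory updates.

**Corollary 14.** *It is undecidable whether some finite-memory strategy makes two initial distributions of a labelled MDP language-equivalent. This holds even under the promise that some history-dependent strategy does.*

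*Proof sketch.* Write $h$ as a difference of two series with non-negative representations, and normalise these to LMCs. Equivalence then forces a freely controlled component of the MDP to generate a normalised copy of $h$. See Appendix D. ∎

The instances can also be read as interval Markov chains in which every interval is a point or $[0,1]$.

**Program invariants.** Consider a program that repeatedly applies one of finitely many linear maps, chosen non-deterministically and without guards. An inductive invariant for the assertion $z\eta\ge0$ is an invariant in the sense of Section 3.

**Corollary 15.** *Let $\mathcal I$ be any class of semialgebraic sets that contains all rational polyhedral cones. There is a fixed program of this kind, with at most 11 variables and a fixed assertion, for which it is undecidable whether a given rational initial vector has an inductive invariant in $\mathcal I$. This holds even under the promise that the assertion is true on all executions.*

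*Proof.* The matrices $M_\sigma$ and the vector $\eta$ do not depend on $n_0$, and $h\ge0$ by Lemma 5. Apply Propositions 6 and 7, the latter with $c_0=0$ and $\delta=\theta=1$. ∎

**Rational series.**

**Corollary 16.** *Given a representation over $\mathbb Z$ of a series that is promised to be non-negative, it is undecidable whether the series has a representation over $\mathbb N$.*

*Proof.* Let $m$ be a common denominator of the entries of $\alpha$ and the $M_\sigma$. The series $m^{|w|+1}h(w)$ has a representation over $\mathbb Z$. If the orbit is unbounded, it has no non-negative representation, by Proposition 7. If the orbit is bounded, it has a non-negative rational representation, by Proposition 6. By a theorem of Fliess [14] (see also [2, Chapter 7]), an integer-valued series with a non-negative rational representation has a representation over $\mathbb N$. ∎

## 7 Conclusion

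Linear algebra decides whether two LMCs have the same language, but no algorithm decides whether a process of finite rank is the language of an LMC. Stationarity, fast mixing, closeness to a fair coin, approximation in total variation distance and quantum memory all leave the problem undecidable.

Two questions remain. Before its binary encoding, our process has rank at most 12, and we do not know the least rank at which undecidability occurs. Also, our processes are close to the fair coin bit by bit, but the ratio $P(w)/2^{-|w|}$ is unbounded. We do not know whether realisability is decidable when this ratio is bounded above and away from zero.

## A Details of Section 3 – Realisation problems

*Proof of Lemma 3.* For the first item, let $z_1,\dots,z_k$ generate the cone. Write
$$\alpha=\sum_i\alpha'_iz_i,\qquad z_iM_a=\sum_jM'_a(i,j)z_j$$
with non-negative coefficients, and put $\eta'_i=z_i\eta\ge0$. Induction on $w$ gives $\alpha M_w=\sum_i(\alpha'M'_w)_iz_i$. So $(\alpha',(M'_a),\eta')$ represents $f$. For rational data the coefficients can be chosen rational, as they solve rational systems of linear inequalities.

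For the second item, delete all indices that lie on no path of positive weight from $\alpha$ to $\eta$. Let $M=\sum_aM_a$. Since $\sum_k\alpha M^k\eta=1$, the series $\sum_kM^k$ now converges entrywise. Its sum is the inverse of the identity minus $M$. Hence $m=\sum_kM^k\eta$ is a positive rational vector.

Start in $i$ with probability $\alpha_im_i$. From $i$, emit $a$ and move to $j$ with probability $M_a(i,j)m_j/m_i$, or stop with probability $\eta_i/m_i$. These probabilities sum to one. The factors $m_i$ cancel along each path, so the output is $w$ with probability $\alpha M_w\eta$. ∎

## B Details of Section 4 – Realisability of series

*Proof of Lemma 4.* Fix a deterministic two-counter machine whose halting problem, with the initial configuration as input, is $\Sigma_1^0$-complete [20]. Its control states are $0,\dots,S-1$. Each non-halting state either increments a counter, or tests a counter and decrements it if it is non-zero.

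Encode control state $s$ with counters $c_1,c_2$ after $i$ steps as
$$n=s+SN,\qquad N=2^{c_1}3^{c_2}5^i .$$
Let $B=6S$ and $N_0=N\bmod6$. Then $n\bmod B=s+SN_0$ and $N=6\lfloor n/B\rfloor+N_0$. So $n\bmod B$ determines the instruction and the outcome of its test.

A step leads to a control state $s'$ and multiplies $N$ by some $\mu\in\{10,15,\frac52,\frac53,5\}$. In a halting state, take $s'=s$ and $\mu=1$. The next code is
$$s'+S\mu N=(B\mu)\lfloor n/B\rfloor+(s'+S\mu N_0).$$
The coefficient $B\mu$ is a positive integer and takes at most six values. The second summand is a non-negative integer, since $\frac52$ is used only when $2\mid N_0$, and $\frac53$ only when $3\mid N_0$.

If the machine halts, the orbit reaches a fixed point. Otherwise $N\ge5^i$ after $i$ steps, and the orbit is unbounded. ∎

## C Details of Section 5 – Realisability of processes

### C.1 Proof of Proposition 9

**Fairness and resets.** Suppose that the current block begins with $w$. The next letter is $\#$ with probability $\lambda_\#f(w)/F(w)$, and it is $\sigma\in\Gamma$ with probability $\lambda_\sigma F(w\sigma)/F(w)$. By Lemma 8 and (4), each of these probabilities equals the corresponding $\lambda$ times a factor in $[1-\varepsilon,\frac{1+\varepsilon}{1-\varepsilon}]$.

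Suppose that $i$ ones of the current codeword have been emitted. The next bit is $0$ if the letter is $\sigma_i$, and $1$ if it is $\sigma_j$ with $j>i$. Since $\lambda_{\sigma_i}=\sum_{j>i}\lambda_{\sigma_j}$, the odds in favour of either bit are at most
$$\frac{1+\varepsilon}{(1-\varepsilon)^2}\le1+4\varepsilon .$$
Hence $P^\circ$ is $\varepsilon$-fair.

A zero occurs only at the end of a codeword. So the second zero of a pattern $00$ encodes $\#$, and $P^\circ(\cdot\mid w00)=P^\circ$.

**Convergence and mixing.** Let $\mathcal P$ be the set of $\varepsilon$-fair processes $Q$ with $Q(\cdot\mid w00)=P^\circ$ for all $w$. The defining conditions are linear equations and non-strict inequalities in the word probabilities. The set $\mathcal P$ is closed under conditioning on a prefix, mixtures, deletion of the first bit, and limits.

Every member of $\mathcal P$ starts with $00$ with probability at least $(2/5)^2$. Couple two members, two bits at a time, so that in each round both emit $00$ with probability at least $4/25$. Once this happens, let them agree forever. Thus deleting the first $2k$ bits from any two members gives processes within distance $(21/25)^k$.

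The shifts of $P^\circ$ therefore form a Cauchy sequence. Their limit $P$ is stationary and belongs to $\mathcal P$. Applying the same bound to $P(\cdot\mid w)$ and $P$ proves the mixing claim.

**A rational representation.** Let $(\tilde\alpha,(\tilde M_\sigma),\tilde\eta)$ be the direct sum of the one-dimensional representation of the constant $1$ and of $(\delta\alpha,(\theta M_\sigma),\eta)$. It represents $f$ and has dimension at most 12.

The matrix $T=\sum_{\sigma\in\Gamma}\lambda_\sigma\tilde M_\sigma$ is block triangular. Its block on the constant is $\frac12$, and its block on $p$ is $\frac{1+\varepsilon}2$. Its block on $(v,e)$ has norm at most $\frac12\theta\rho^B\le\frac12$, because each $M_\sigma$ multiplies $\max(\|v\|,|e|)$ by at most $\rho^B$. Hence $\phi=\frac12\sum_kT^k\tilde\eta$ is a computable rational vector, and $F(w)=\tilde\alpha\tilde M_w\phi$.

Put $H_\sigma=\lambda_\sigma\tilde M_\sigma$ for $\sigma\in\Gamma$, and $H_\#=\tilde\eta\tilde\alpha/(2Z)$. Then $(\tilde\alpha/Z,(H_\sigma),\phi)$ represents the law of $w_1\#w_2\#\cdots$.

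For the binary encoding, take $q$ copies of this space, indexed by the number $i\in\{0,\dots,q-1\}$ of pending ones. Start in copy $0$ with $\tilde\alpha/Z$, and define the rest as follows.

- The bit $0$ maps copy $i$ to copy $0$ by $H_{\sigma_i}$.
- The bit $1$ maps copy $i$ identically to copy $i+1$ if $i<q-1$, and maps copy $q-1$ to copy $0$ by $H_{\sigma_q}$.
- The final vector on copy $i$ is $\sum_{j\ge i}H_{\sigma_j}\phi$.

This represents $P^\circ$ in dimension at most $12q$. Minimise it to obtain $(\gamma,(G_0,G_1),\zeta)$, and let $G=G_0+G_1$. The numbers $\gamma G^kG_w\zeta$ converge to $P(w)$, and the vectors $G_w\zeta$ span the space. So $\gamma G^k$ converges to a vector $\gamma^*$, and $(\gamma^*,(G_0,G_1),\zeta)$ represents $P$.

On the span of the vectors $\gamma G^k$, the powers of $G$ converge. Their limit is the projection onto the fixed space of $G$ along the image of $G$ minus the identity. Hence $\gamma^*$ is rational and computable. ∎

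### C.2 Proof of Proposition 12

Let $P$ be the process and $k$ the dimension. Minimality gives $\sum_aM_a\eta=\eta$ and, by stationarity, $\alpha\sum_aM_a=\alpha$. The perturbed matrices satisfy both identities too.

Let $X$ be the closed convex hull of the vectors $\alpha M_w/P(w)$ with $P(w)>0$. It is compact: by minimality, each coordinate is a fixed linear combination of conditional probabilities. For the same reason, $P(w)=0$ implies $\alpha M_w=0$. Thus each $M_a$ maps the closed cone $\mathbb R_{\ge0}X$ into itself.

The vectors $\alpha M_w$ with $|w|\le k$ span the space. By stationarity, $\alpha=\sum_{|w|=j}\alpha M_w$ for every $j$. Averaging over $j\le k$ expresses $\alpha$ as a convex combination, with positive weights, of an affinely spanning subset of $X$. So $\alpha$ is in the relative interior of $X$.

It follows that $X'=(1-\chi)X+\chi\alpha$ is a compact subset of the relative interior of $X$. Choose a polytope $\Pi$ with $X'\subseteq\Pi\subseteq X$. For $z\in\Pi$, write $zM_a=mz'$ with $m\ge0$ and $z'\in X$. Then $m=zM_a\eta$, and the perturbed matrix maps $z$ to
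$$m\bigl((1-\chi)z'+\chi\alpha\bigr)\in\mathbb R_{\ge0}\Pi .$$
As $\alpha\in\Pi$, the cone $\mathbb R_{\ge0}\Pi$ is an invariant of the perturbed representation.

Apply the construction of Lemma 3 to the vertices of $\Pi$. Every vertex $z$ has $z\eta=1$. So the resulting initial vector is a distribution, and the resulting matrices sum to a stochastic matrix. This is a transition-labelled chain for the perturbed process. ∎

## D Details of Section 6 – Consequences

*Proof of Corollary 14.* Split each entry of the representation of $h$ into its positive and negative parts, and record the sign of a path in the index. This gives $h=h^+-h^-$, where $h^+$ and $h^-$ have computable non-negative rational representations. By adding $1$ to both, we may assume that they are positive.

Choose a rational $\lambda>0$ small enough that the sums $Z_\pm=\sum_w\lambda^{|w|}h^\pm(w)$ converge. They are rational and computable. Since $h\ge0$ and $h\neq0$, we have $Z_+>Z_->0$.

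Let $\triangleright$ be a new label. Define processes $Q_+$, $Q_-$ and $R$ by giving the infinite word $\triangleright w\#^\omega$ the respective probabilities
$$\frac{\lambda^{|w|}h^+(w)}{Z_+},\qquad \frac{\lambda^{|w|}h^-(w)}{Z_-},\qquad \frac{\lambda^{|w|}h(w)}{Z_+-Z_-}.$$
With $m=Z_-/Z_+$, we have $Q_+=mQ_-+(1-m)R$. By Lemma 3, we can compute LMCs for $Q_+$ and $Q_-$.

The MDP is the disjoint union of these two LMCs and a free component. The free component has one state for each label, and its actions move deterministically to any chosen state of that component. The first initial distribution starts the LMC for $Q_+$. The second starts the LMC for $Q_-$ with probability $m$, and the free state labelled $\triangleright$ with probability $1-m$. A strategy makes them language-equivalent exactly when the free component generates $R$.

A history-dependent strategy achieves this by following the conditional probabilities of $R$. If a finite-memory strategy achieves it, then the pairs of a state and a memory value form an LMC for $R$. Conversely, given an LMC for $R$, a strategy can keep the state of that LMC in memory. It draws the next label as its action, and then draws the next memory value conditionally on that label.

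It remains to note that $R$ is realisable exactly when the orbit is bounded. If the orbit is bounded, this follows from Proposition 6 and Lemma 3. If $R$ is realisable, then $w\mapsto R(\triangleright w\#)$ has a non-negative representation. After rescaling, so does $h$, and Proposition 7 shows that the orbit is bounded. ∎
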